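\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate, mathrsfs}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Haus}{\mathcal{H}}

\title{Causal geometries, positive energy, and the shape of the light cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every continuous field of proper convex cones is a limit of the causal structures of uniformly bounded Lorentzian metrics. It is shown that if the metrics satisfy the null energy condition, then the limiting cones are quadratic, in every dimension $n\ge3$. No convergence of the metrics is assumed, and no bound on their derivatives or affine parameters. A smooth limit also acquires a conformal scale in which the null energy condition holds. The proof uses stable matchings and the Raychaudhuri--Sachs equation to pass flux between crossing beams of light.
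\end{abstract}

\maketitle

\section{Introduction}

Riemann adopted a quadratic line element as the simplest of many possibilities, and Weyl \cite{Weyl} later devoted a book to justifying the choice. For space-time the heart of the question is the light cone: why should it be a quadric? The axiomatic answer of Ehlers, Pirani and Schild \cite{EPS} rests on a differentiability postulate that one is free to drop \cite{LP}. Holland and Sparling \cite{HS} showed that much of gravitation survives for cones of general shape. Their \emph{causal geometries} have null geodesics, a Weyl tensor and a Raychaudhuri--Sachs equation. The singularity theorem that they anticipated was proved by Aazami and Javaloyes \cite{AJ} and by Minguzzi \cite{Minguzzi}, and the local invariants were determined by Makhmali \cite{Makhmali}. Within this theory positive energy says nothing about the shape of the cones, since locally the defining function can always be chosen to make the tidal force trace-free \cite[Appendix B]{HS}.

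The present paper asks whether these geometries can arise from Einstein's theory itself. A finely structured mixture of isotropic media can have wave fronts that are far from ellipsoidal. One might expect, in the same way, that a space-time with strong gravitational fields on small scales is described on large scales by a non-quadratic causal geometry. To make the question precise, consider Lorentzian metrics $g_j$ that lie, as quadratic forms, between two fixed Lorentzian metrics:
\[ g_-\le g_j\le g_+ . \]
This is the hyperbolic counterpart of uniform ellipticity. It allows oscillations of large amplitude and arbitrary frequency, in space and in time. We ask only that the causal relations of the $g_j$ converge.

Our first result (Theorem \ref{mixture}) confirms the expectation when there is no energy condition: every causal geometry with convex cones is such a limit. Our main result (Theorem \ref{main} and its corollaries) is that the null energy condition excludes all of the non-quadratic ones. \emph{If $\Ric_{g_j}(k,k)\ge0$ for all null vectors $k$, then every tangent cone of the limiting causal relation is quadratic.} A limit given by a continuous cone field is therefore a Lorentzian conformal structure, and a limit with bounded redshift, however rough, is Minkowskian at almost every point. Our third result (Theorem \ref{scale}) is that lengths reappear. Although only the causal relations converge, a smooth limit carries a conformal scale, with bounds inherited from $g_\pm$, in which the energy is again positive.

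The Riemannian model for the main result is the theorem of Cheeger and Colding \cite{CC} that limits of manifolds with Ricci curvature bounded below have Euclidean tangent cones almost everywhere, and so are never properly Finslerian; see also \cite{AGS}. Those arguments use harmonic functions or the heat flow. The corresponding Lorentzian property was formulated in \cite{Octet}, and its stability under limits is recorded as an open problem by Braun, Gigli, McCann and Vincini \cite{BGMV}. Our theorem answers the light cone form of this question for bounded sequences. Its curvature hypothesis follows from any lower bound on the timelike Ricci curvature, even one depending on $j$. In the high-frequency limits of Burnett \cite{Burnett} and of Green and Wald \cite{GW}, and in the stability theorem of Mondino, Ryborz and S\"amann \cite{MRS}, the metrics converge uniformly, so that the limiting cones are quadratic from the outset. Cavalletti, Manini and Mondino proved that the null energy condition is stable under $C^1$ convergence \cite{CMM1}, and under convergence of null hypersurfaces together with their affine parameters and measures \cite{CMM2}. No such data are available here.

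The idea of the proof is that a surface has the same area for both of the null hypersurfaces passing through it. Call an achronal family of light rays a \emph{beam} if it is weighted so that its flux through any surface is at most the area. By the Raychaudhuri--Sachs equation, this need only be checked at the two ends. Given two parallel beams, we match the rays of the first with those of the second so as to produce a new beam that crosses both and has the same flux. Suppose that the limiting cone is constant, that the old and new beams have null directions $v$ and $v'$, and that $p$ and $p'$ are the covectors tangent to the cone along them. The operation multiplies the density of the beam by $p'(v)/p(v')$.

For example, on the cone $dt^4=dx^4+dy^4$ take the directions $(1,1,0)$, $(1,a,b)$ and $(1,0,1)$, where $a^4+b^4=1$ and $a,b\neq1$. One circuit through these three multiplies the density by
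\[ \frac{1+a+a^2}{1+b+b^2}, \]
which is nearly $3$ when $a=-b=2^{-1/4}$. Repeating the circuit gives beams of arbitrarily high density, which a bounded metric cannot carry. Only quadrics have no circuit with a gain.

Transport of measures along a given null hypersurface was related to the energy condition by Ketterer \cite{Ketterer} and in \cite{CMM1}, and the comparison of areas where null hypersurfaces cross is familiar from holography \cite{Wall}. Here the hypersurface itself has to be found. We obtain it from the algorithm of Gale and Shapley \cite{GS}, in the version with salaries of Crawford and Knoer \cite{CK}; continuous versions appear in \cite{NS}. The last step of the argument resembles Blaschke's characterization of ellipsoids by the symmetry of orthogonality.

Two questions are left open. We do not show that an arbitrary limit, with no continuity or redshift hypothesis, has tangent cones almost everywhere. Nor do we treat Gromov--Hausdorff limits without the bounds $g_\pm$, although Theorem \ref{mixture} shows that these bounds cannot simply be omitted.

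\section{Preliminaries}

\subsection{Bounded sequences of metrics}
Let $M$ be a smooth manifold of dimension $n\ge3$, put $d=n-2$, and fix a smooth function $t$ on $M$. By a \emph{metric} we mean a Lorentzian metric for which $dt$ is timelike, time oriented so that $t$ increases. Metrics are smooth unless the contrary is stated. A metric has \emph{positive energy} if $\Ric(k,k)\ge0$ for all null $k$.

\begin{definition}
A sequence of metrics $g_j$ is \emph{bounded} if there are continuous metrics $g_\pm$ such that $g_-(w,w)\le g_j(w,w)\le g_+(w,w)$ for all $j$ and all $w\in TM$.
\end{definition}

In coordinates $x=(t,\xi)\in\R\times\R^{n-1}$, and for $\Lambda\ge1$, call $g$ a \emph{$\Lambda$-metric} if
\[ -\Lambda\,dt^2+\Lambda^{-1}|d\xi|^2\le g\le-\Lambda^{-1}dt^2+\Lambda|d\xi|^2 . \]
Its causal curves have speed $|d\xi/dt|\le\Lambda$, and curves of speed less than $\Lambda^{-1}$ are timelike. A \emph{diamond} is a translate of a set $\{|\xi|<\Lambda(R-|t|)\}$. Curves of speed at most $\Lambda$ with endpoints in a compact part of a diamond stay in a compact part of it. So a $\Lambda$-metric on a diamond is globally hyperbolic, and its causal relation is closed.

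If $g_j$ is bounded, choose coordinates near a given point in which $\partial_t$ is timelike for $g_+$. Then $g_\pm$ and all the $g_j$ are $\Lambda$-metrics near that point, for a single $\Lambda$. Since $t$ increases along their causal curves, none of these curves can leave and re-enter a sufficiently small diamond about the point. Only diamonds with these properties are used in $M$.

Let $D$ be a diamond and $J_j\subset D\times D$ the causal relation of $g_j$. Define two relations on $D$:
\begin{itemize}
\item $x\preceq x'$ if $(x,x')$ is a limit of points of $J_j$ along a subsequence. This relation is closed.
\item $x\ll x'$ if, whenever $x_j\to x$ and $x_j'\to x'$, the point $x_j'$ lies in the $g_j$-chronological future of $x_j$ for all large $j$.
\end{itemize}
Because curves of small speed are timelike for every $g_j$,
\begin{equation}\label{push}
(x+\delta\partial_t,\,x'-\delta\partial_t)=\lim_{j\to\infty}z_j,\quad z_j\in J_j,\quad\delta>0
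\qquad\Longrightarrow\qquad x\ll x' .
\end{equation}

\subsection{Causal geometries and their tangent cones}
A \emph{causal geometry} $C$ assigns to each $x\in M$ the closed cone $C_x\subset T_xM$ over a convex body in the hyperplane $dt=1$, the body depending continuously on $x$. It is \emph{regular} if the boundaries of the cones, less their vertices, form a smooth bundle with a defining function of nondegenerate Hessian. This is the Lorentzian case of \cite{HS}. A cone is \emph{quadratic} if the body is an ellipsoid, that is, if it is the future cone of a Lorentzian form. A Lipschitz curve is \emph{$C$-causal} if its velocity lies in $C$ almost everywhere. A \emph{timelike arc} is a smooth curve on $[0,1]$ whose velocity is interior to $C$.

\begin{definition}\label{convergence}
The metrics $g_j$ \emph{converge causally} to $C$ if:
\begin{enumerate}[(i)]
\item every uniform limit, along a subsequence, of equi-Lipschitz $g_j$-causal curves is $C$-causal;
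\item every timelike arc of $C$ is a uniform limit of $g_j$-causal curves.
\end{enumerate}
\end{definition}

For a bounded sequence converging causally to $C$, points of a diamond with $x\preceq x'$ are joined by a $C$-causal curve, by the Arzel\`a--Ascoli theorem. Points joined by a timelike arc satisfy $x\ll x'$, by \eqref{push}.

For an arbitrary bounded sequence, a subsequence of the sets $J_j$ converges to a closed set $J\subset D\times D$. We call any such $J$ a \emph{limit relation}. For a closed convex cone $C\subset\R^n$, put $J_C=\{(a,b):b-a\in C\}$.

\begin{definition}
A closed convex cone $C$ is a \emph{tangent cone} of $J$ at $x$ if $r^{-1}(J-(x,x))\to J_C$ along some sequence $r\to0^+$.
\end{definition}

\begin{lemma}\label{tangent}
If a bounded sequence converges causally to a causal geometry $C$, then $C_x$ is a tangent cone at $x$ of every limit relation.
\end{lemma}

\begin{proof}
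If $b-a$ is interior to $C_x$, then the segment from $x+ra$ to $x+rb$ is a timelike arc for small $r$, so its ends are $J$-related. Conversely, let $(x+ra_r,x+rb_r)\in J$, with $a_r\to a$ and $b_r\to b$. These points are joined by a $C$-causal curve within distance $O(r)$ of $x$. A covector $p$ that is positive on $C_x\setminus0$ is nonnegative on the nearby cones, so $p(b-a)\ge0$. Hence $b-a\in C_x$.
\end{proof}

\subsection{Stable matchings}
In the next lemma one should think of emitters, who wish to send as late as possible, and receivers, who wish to hear as early as possible. The set $\mathscr K$ lists the feasible signals. An unmatched emitter is placed at $-1$ and an unmatched receiver at $1$.

\begin{lemma}\label{matching}
Let $\mu_0,\mu_1$ be finite measures on compact metric spaces $P_0,P_1$. Let $\mathscr K$ be a compact subset of $(P_0\times\R)\times(P_1\times\R)$, whose points are written $(\omega_0,c_0,\omega_1,c_1)$. There are a measure $\Pi$ on $\mathscr K\cap\{c_0\ge-1,\ c_1\le1\}$, with marginals $\Pi_i$ on $P_i\times\R$, and measures $\nu_i$ on $P_i$, with the following properties. The measures
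\[ \hat\mu_0=\Pi_0+\nu_0\otimes\delta_{-1},\qquad \hat\mu_1=\Pi_1+\nu_1\otimes\delta_1 \]
project to $\mu_0$ and $\mu_1$, and $\supp\hat\mu_0\times\supp\hat\mu_1$ does not meet the interior of $\mathscr K$.
\end{lemma}

\begin{proof}
Approximate $\mu_i$ weakly, as $k\to\infty$, by finite lists of atoms of mass $1/k$. Form a bipartite graph on the two lists, with an edge from $\omega_0$ to $\omega_1$ for each pair $c_0\ge-1$, $c_1\le1$ in $k^{-1}\mathbb Z$ such that $(\omega_0,c_0,\omega_1,c_1)\in\mathscr K$. Each emitter orders its edges with larger $c_0$ first, and each receiver with smaller $c_1$ first, ties being broken arbitrarily. As long as some emitter has no offer on hold and has an untried edge, it offers its best untried edge. The receiver holds the best offer made to it so far and rejects the others.

This process ends with a matching. Label each matched vertex by the value of $c_i$ on its edge, each unmatched emitter by $-1$, and each unmatched receiver by $1$. An edge that was never offered has $c_0$ at most the label of its emitter. An edge that was offered has $c_1$ at least the label of its receiver. So no edge strictly improves both labels.

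Give mass $1/k$ to each matched edge and each unmatched vertex, and pass to weak limits $\Pi,\nu_0,\nu_1$. A point of $\supp\hat\mu_0\times\supp\hat\mu_1$ is a limit of pairs of labelled vertices $(\omega_0^k,c_0^k,\omega_1^k,c_1^k)$. If it were interior to $\mathscr K$, then for large $k$ the point $(\omega_0^k,c_0^k+1/k,\omega_1^k,c_1^k-1/k)$ would be an edge improving both labels.
\end{proof}

\section{Mixtures of metrics}

Without an energy condition, nothing distinguishes the quadrics. The following is a causal analogue of the approximation of Finsler by Riemannian metrics due to Braides, Buttazzo and Fragal\`a \cite{BBF}.

\begin{theorem}\label{mixture}
Every causal geometry $C$ is the causal limit of a bounded sequence of metrics. On any relatively compact open set, these metrics can be given positive energy by conformal rescalings, if boundedness is not required.
\end{theorem}

\begin{proof}
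Choose a smooth vector field $T$ interior to $C$ with $dt(T)=1$, and a smooth positive semidefinite form $h$ whose kernel is spanned by $T$. Choose smooth functions $0<\lambda_+<\lambda_-$ such that the future cones of $g_+=h-\lambda_+dt^2$ lie in $C$, and the nonzero vectors of $C$ are timelike for $g_-=h-\lambda_-dt^2$. Measure distances with a complete Riemannian metric.

Since $n\ge3$, a timelike arc can be perturbed to miss finitely many others. So there are pairwise disjoint timelike arcs $\beta_1,\beta_2,\dots$ that are uniformly dense among all timelike arcs. For $j\ge3$, let $\sigma_j\in(0,1]$ be less than the mutual distances of $\beta_1,\dots,\beta_j$, and surround these $j$ arcs by closed tubes of radius $\sigma_j/j$. Put $g_j=h-\lambda_jdt^2$, where $\lambda_+\le\lambda_j\le\lambda_-$, with $\lambda_j=\lambda_-$ on the $j$ arcs and $\lambda_j=\lambda_+$ outside the tubes. The sequence is bounded. Each $\beta_k$ is $g_j$-timelike for $j\ge k$, which gives (ii) of Definition \ref{convergence}.

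For (i), let $\gamma_j\to\gamma$. Suppose that $\gamma([a,b])$ lies in a diamond on which a constant covector $p$ is nonnegative on $C$. Follow $\gamma_j|_{[a,b]}$ until it first meets a tube, skip to its last point in that tube, and repeat. Between two skips the curve travels at least $\sigma_j/3$, so there are $O(1/\sigma_j)$ skips. The parts not skipped are $g_+$-causal, and $p$ does not decrease along them. The ends of a skipped part are within $\sigma_j/j$ of points $z,z'$ of one arc $\beta_k$, with $t(z')\ge t(z)-O(\sigma_j/j)$. The part of $\beta_k$ between $z$ and $z'$ stays in the diamond, is $C$-causal and has bounded speed, so $p(z'-z)\ge-O(\sigma_j/j)$. Adding up gives $p(\gamma_j(b)-\gamma_j(a))\ge-O(1/j)$, and thus $p(\gamma(b)-\gamma(a))\ge0$. Near a point $x$ this applies to every $p$ positive on $C_x\setminus0$. So $\gamma$ is $C$-causal.

Finally, for a positive function $\chi$ and a null vector $k$,
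\begin{equation}\label{conformal}
\Ric_{\chi^{-2}g}(k,k)=\Ric_g(k,k)+(n-2)\,\chi^{-1}\nabla^2\chi(k,k).
\end{equation}
For $\chi=e^{at}$ the last term is $(n-2)(a^2dt(k)^2+a\nabla^2t(k,k))$. So $e^{-2a_jt}g_j$ has positive energy on a given compact set when $a_j$ is large enough.
\end{proof}

\section{Beams}

In this section $g$ is a single $\Lambda$-metric of positive energy on a diamond $D$. Constants denoted by $K$ may depend on derivatives of $g$. They serve only to justify differentiation, and do not enter the final estimates.

A \emph{patch} is a Lipschitz map $f:E\to D$, where $E$ is a compact subset of a $d$-dimensional $C^1$ submanifold of a Euclidean space. Its area is
\[ \Area(f)=\int_E\bigl|\det g(df\,e_a,df\,e_b)\bigr|^{1/2}\,d\Haus^d, \]
where $e_1,\dots,e_d$ is an orthonormal tangent basis. A \emph{segment} is a causal curve on a compact interval, parametrized by $t$. A set of segments is \emph{achronal} if no two points of their union are chronologically related. The members of such a set are null geodesics \cite{Penrose}.

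\begin{definition}
A \emph{beam} over a compact interval $I$ is a finite measure $\pi$ on the segments with domain $I$, whose support is compact and achronal, and such that
\[ \pi\{\gamma:\gamma\text{ meets }f(E)\}\le\Area(f)\qquad\text{for every patch }f. \]
\end{definition}

\subsection{Regularity of achronal families}
Achronal rays are well behaved away from their ends. Compare the treatment of horizons in \cite{CDGH}.

\begin{lemma}\label{regularity}
Let $Z$ be a compact achronal set of segments, and let $r>0$. Let $N_r$ be the set of points $\gamma(s)$ with $\gamma\in Z$ and $s$ at least $r$ from the ends of its domain. Then $N_r$ lies in the graph $t=\tau(\xi)$ of a $C^{1,1}$ function, whose tangent space at each such point $\gamma(s)$ is $\dot\gamma(s)^\perp$. For two such points, and any $s_*$ in both domains,
\begin{equation}\label{lipschitz}
|\gamma(s_*)-\gamma'(s_*)|\le K|\gamma(s)-\gamma'(s')| .
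\end{equation}
\end{lemma}

\begin{proof}
For $x=(s,\xi)=\gamma(s)$ in $N_r$, let $\ell$ be the affine function with graph $x+\dot\gamma(s)^\perp$. This hyperplane contains no timelike vector, so $|\nabla\ell|\le\Lambda$. Fix a small $r_0<r$. Near $x$, the future light cone of $\gamma(s-r_0)$ and the past light cone of $\gamma(s+r_0)$ are graphs of smooth functions $\tau^+$ and $\tau^-$, both tangent to $\ell$ at $\xi$. By compactness they are defined on a ball about $\xi$ of uniform radius, with uniform $C^2$ bounds.

Use primes for the same objects at a second point $\gamma'(s')$. A point above the graph of $\tau^+$ and below that of $\tau'^-$ would lie chronologically between $\gamma(s-r_0)$ and $\gamma'(s'+r_0)$. So $\tau'^-\le\tau^+$, and likewise $\tau^-\le\tau'^+$. Where these functions are defined, it follows that
\[ |\ell(\zeta)-\ell'(\zeta)|\le K\bigl(|\zeta-\xi|^2+|\zeta-\xi'|^2\bigr). \]
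Hence $|\ell(\xi)-\ell'(\xi)|\le K|\xi-\xi'|^2$ and $|\nabla\ell-\nabla\ell'|\le K|\xi-\xi'|$ for nearby $\xi,\xi'$, and so for all of them after increasing $K$. These are the hypotheses of Whitney's extension theorem for $C^{1,1}$ functions \cite[Ch.~VI]{Stein}, which provides $\tau$. The velocity $\dot\gamma(s)$ is a smooth function of $x$ and $\nabla\ell$, so it is Lipschitz on $N_r$. The geodesic equation then gives \eqref{lipschitz}.
\end{proof}

\begin{lemma}\label{upper}
If the segments of a beam $\pi$ over $I$ have their $\xi$-coordinates in a compact set $B$, then $|\pi|\,|I|\le\Lambda^{1+d/2}|B|$.
\end{lemma}

\begin{proof}
Let $S_s=\{\gamma(s):\gamma\in\supp\pi\}$, for $s$ at least $r$ from the ends of $I$. On $N_r$ we have $0<|\nabla\tau|\le\Lambda$, so $S_s$ is a compact subset of a $C^1$ level surface of $\tau$. Every segment meets it, whence $|\pi|\le\Lambda^{d/2}\Haus^d(S_s)$. The coarea formula gives $\int\Haus^d(S_s)\,ds\le\Lambda|B|$. Let $r\to0$.
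\end{proof}

\subsection{The Raychaudhuri--Sachs effect}
Let $A$ be the area density along a generator of a smooth null hypersurface, let $k$ be the affinely parametrized tangent, and let $\sigma$ be the shear. With primes for affine derivatives, the Raychaudhuri--Sachs equation reads
\begin{equation}\label{RS}
(A^{1/d})''=-\frac1d\bigl(\Ric(k,k)+|\sigma|^2\bigr)A^{1/d}.
\end{equation}
So, on an interval where it is positive, $A$ is at least the smaller of its two end values. This statement does not involve the affine parameter, and it is the only consequence of positive energy that we use.

\begin{lemma}\label{focusing}
Let $\Pi$ be a finite measure on a compact achronal set $Z$ of segments, whose domains contain $I$ in their interiors. Suppose that distinct members of $Z$ lie on distinct geodesics. Denote the initial and final points of $\gamma$ by $z_0(\gamma)$ and $z_1(\gamma)$. Suppose that, for $i=0,1$:
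\begin{enumerate}
\item there is a $C^1$ hypersurface that every $\gamma\in Z$ meets transversally at $z_i(\gamma)$;
\item $\Pi\{\gamma:z_i(\gamma)\in f(E)\}\le\Area(f)$ for every patch $f$.
\end{enumerate}
Then restricting the segments to $I$ turns $\Pi$ into a beam.
\end{lemma}

\begin{proof}
Fix $s_*\in I$. By Lemma \ref{regularity}, the map $\gamma\mapsto\gamma(s_*)$ identifies $Z$ with a compact subset $S$ of a $C^{1,1}$ surface $S'\subset\{\tau=s_*\}$ in the slice $t=s_*$. For $y\in S'$, let $\gamma_y$ be the geodesic tangent to the future null normal of $S'$ on which $d\tau>0$. It depends in a Lipschitz way on $y$, and for $y\in S$ it extends the corresponding segment. The end times $s_0(y),s_1(y)$ of the segments are continuous on $S$. By (1) and the implicit function theorem they are Lipschitz.

Almost every $y\in S$ is a density point of $S$ at which the normal of $S'$ is differentiable. Call these points good. At a good point, the fields $\partial_w\gamma_y(s)$, for $w\in T_yS'$, are those of the normal congruence of a smooth surface that osculates $S'$. In particular they are orthogonal to $\dot\gamma_y$. Let $A(y,s)$ be their area density. Adding multiples of $\dot\gamma_y$ to the fields does not change it.

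If $s_0(y)<s<s_1(y)$, then \eqref{lipschitz} gives $|y-y'|\le K|\gamma_y(s)-\gamma_{y'}(s)|$ for $y'\in S$ near $y$. As $y$ is a density point, $|w|\le K|\partial_w\gamma_y(s)|$ for all $w$. The fields are tangent to a spacelike slice, so $A(y,s)>0$. Therefore \eqref{RS} applies, and
\[ A(y,s)\ge\min_{i=0,1}A(y,s_i(y))\qquad(s\in I). \]
The patch $y\mapsto\gamma_y(s_i(y))$ has area density $A(y,s_i(y))$ almost everywhere. Applying (2) to its restrictions to compact subsets of $S$ shows that $\Pi=\rho\,\Haus^d$, with $\rho(y)\le A(y,s_i(y))$ for both values of $i$. Hence, for almost every $y$, we have $\rho(y)\le A(y,s)$ for all $s\in I$.

Now let $f:E\to D$ be any patch, and let $E'$ be the compact set that it maps into the restricted segments. On $E'$ we have $f(e)=\gamma_{y(e)}(s(e))$, where $s(e)$ and $y(e)$ are Lipschitz, the latter by \eqref{lipschitz}. By the area formula, almost every $e$ at which the Jacobian $\operatorname{Jac}y$ is nonzero is mapped to a good point where $\rho\le A$. At such $e$ the area density of $f$ is $A(y(e),s(e))\operatorname{Jac}y$. So
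\[ \Pi(y(E'))\le\int_{E'}\rho(y(e))\operatorname{Jac}y\,d\Haus^d\le\Area(f).\qedhere \]
\end{proof}

\section{Transfer of flux}

Now let $g_j$ be a sequence of $\Lambda$-metrics of positive energy on a diamond $D$. The letter $Y$ denotes a closed ball in $\R^d$, and $m$ a positive constant.

\begin{definition}
Let $F:Y\times I\to D$ be a smooth embedding.
\begin{itemize}
\item The pair $(F,m)$ is a \emph{pencil} over $I$ if $t(F(y,s))=s$. Let $\pi_F$ be the image of $m\,dy$ under $y\mapsto F(y,\cdot)$. The pencil is \emph{attained} if there are $g_j$-beams over $I$ converging weakly to $\pi_F$.
\item The pair $(F,m)$ is a \emph{ruler} if the image of $F$ lies in a slice of constant $t$, and every compact subset $B$ of that slice satisfies
\[ m\,|\{y:F(y,\cdot)\text{ meets }B\}|\le\Lambda^{-d/2}\Haus^d(B). \]
\item A \emph{screen} is an attained pencil or a ruler.
\end{itemize}
\end{definition}

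Attainment does not depend on the diamond containing the pencil. Rulers will be used to produce the first beams, and beams to produce further ones.

\begin{lemma}\label{transfer}
Let $(F,m)$ be a pencil over $I$, and let $(F_0,m)$ and $(F_1,m)$ be screens with the same $Y$ and $m$. Suppose that $t<\min I$ on the image of $F_0$, and $t>\max I$ on the image of $F_1$. Let $u$ be a smooth function on $D$ such that $x\preceq x'$ implies $u(x)\le u(x')$. Suppose that along each curve $F_i(y,\cdot)$ the function $u$ has positive derivative and vanishes at an interior point. For small $c$, let $x_i(y,c)$ be the point of this curve where $u=c$. Assume the following.
\begin{enumerate}[(a)]
\item If $x_0(y,0)\preceq z\preceq x_1(y',0)$ and $t(z)\in I$, then $z=F(y,t(z))$.
\item For each $\eta>0$ and all sufficiently small $\varepsilon>0$, there is a sequence $w_k\to0$ in $\R^d$ such that
\[ x_0(y,\varepsilon c_0)\ll x_1(y+w_k,\varepsilon c_1) \]
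whenever $y,y+w_k\in Y$, $c_0,c_1\in[-1,1]$ and $c_1\ge c_0+\eta$.
\end{enumerate}
Then $(F,m)$ is attained.
\end{lemma}

\begin{proof}
Fix $\eta>0$. Choose $\varepsilon$ so small that (b) applies, that $x_i(y,c)$ is defined for $|c|\le3\varepsilon$, and that
\begin{equation}\label{close}
x_0(y,c)\preceq z\preceq x_1(y',c'),\quad|c|,|c'|\le2\varepsilon,\quad t(z)\in I
\quad\Longrightarrow\quad|z-F(y,t(z))|<\eta .
\end{equation}
The last is possible by (a) and compactness, since $\preceq$ is closed. The objects below depend on $j$, and $o(1)$ refers to $j\to\infty$.

\emph{The screens for $g_j$.} For $i=0,1$ we construct a compact metric space $P_i$, a measure $\mu_i$ on it, and continuous maps $y:P_i\to Y$ and $X_i:P_i\times[-2,2]\to D$. They will satisfy $y_*\mu_i\to m\,dy$, together with $X_i(\omega,c)=x_i(y(\omega),\varepsilon c)+o(1)$ uniformly, and
\begin{equation}\label{screen}
\mu_i\{\omega:X_i(\omega,\cdot)\text{ meets }f(E)\}\le\Area(f)\qquad\text{for every patch }f.
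\end{equation}
For a ruler take $P_i=Y$, $\mu_i=m\,dy$ and $X_i(y,c)=x_i(y,\varepsilon c)$. Almost everywhere on the set that $f$ maps into the slice, $df$ is tangent to the slice, where $g_j\ge\Lambda^{-1}|d\xi|^2$. This gives \eqref{screen}.

For an attained pencil, let $\pi_j\to\pi_{F_i}$ be beams. There are $\delta_j\to0$ such that all but $o(1)$ of the mass of $\pi_j$ lies within $\delta_j$ of the curves $F_i(y,\cdot)$. Lift this part of $\pi_j$ to a measure $\mu_i$ on
\[ P_i=\{(\gamma,y)\in\supp\pi_j\times Y:\ \sup|\gamma-F_i(y,\cdot)|\le\delta_j\}, \]
and put $X_i((\gamma,y),c)=\gamma\bigl(t(x_i(y,\varepsilon c))\bigr)$. Then \eqref{screen} holds because $\pi_j$ is a beam.

\emph{The matching.} Apply Lemma \ref{matching} to
\[ \mathscr K=\{(\omega_0,c_0,\omega_1,c_1):\ |c_0|,|c_1|\le2,\ (X_0(\omega_0,c_0),X_1(\omega_1,c_1))\in J_j\}. \]
The monotonicity of $u$ gives $c_1\ge c_0-o(1)$ on $\mathscr K$. Hence $|c_i|\le1+o(1)$ on $\supp\hat\mu_i$. For large $j$, a chronologically related pair from these supports would therefore be interior to $\mathscr K$. Thus
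\begin{equation}\label{stable}
\text{no point of }X_0(\supp\hat\mu_0)\text{ chronologically precedes a point of }X_1(\supp\hat\mu_1).
\end{equation}
Lift $\Pi$ to the compact space of pairs consisting of a point of $\supp\Pi$ and a segment from $X_0(\omega_0,c_0)$ to $X_1(\omega_1,c_1)$. Let $Z$ be the compact set of segments that occur. It is achronal by \eqref{stable}, and $|u|\le\varepsilon+o(1)$ along its members.

\emph{The matched segments form a beam.} We check the hypotheses of Lemma \ref{focusing} at the initial points, the final points being symmetric. Condition (2) follows from \eqref{screen}. If the screen is a ruler, then a geodesic meets its slice transversally and at most once.

Suppose that the screen is an attained pencil. The initial points lie in a set $N_r$ of the old beam, and so in the hypersurface of Lemma \ref{regularity}. A new segment is tangent to this hypersurface at its initial point only if it lies on the same geodesic as the old segment through that point. It would then contain the final point of the old segment, where $u\ge3\varepsilon-o(1)$. This is impossible for large $j$, so (1) holds. Suppose next that two members of $Z$ on one geodesic had different initial points, with $x$ before $x'$. A null geodesic with a corner at $x'$ would then join $x$ to the final point of the old segment through $x'$, contrary to the achronality of the old beam.

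So the geodesic determines both ends of a member of $Z$. Lemma \ref{focusing} now gives a $g_j$-beam $\pi_j'$ over $I$.

\emph{Almost everything is matched.} From the definition of $\hat\mu_i$,
\begin{equation}\label{balance}
\int c_1\,d\hat\mu_1-\int c_0\,d\hat\mu_0=\int(c_1-c_0)\,d\Pi+|\nu_0|+|\nu_1|\ge|\nu_0|-o(1).
\end{equation}
Pass to a subsequence that realizes $\limsup|\nu_0|$, and along which the images of $\hat\mu_i$ under $(\omega,c)\mapsto(y(\omega),c)$ converge. The limits are measures $\theta_i$ on $Y\times[-1,1]$, both projecting to $m\,dy$. By \eqref{stable}, the relation $x_0(y,\varepsilon c_0)\ll x_1(y',\varepsilon c_1)$ fails for all $(y,c_0)\in\supp\theta_0$ and $(y',c_1)\in\supp\theta_1$.

Let $h_i(y)$ be the conditional mean of $c$ under $\theta_i$. By (b), $h_1(y+w_k)\le h_0(y)+\eta$ for almost all $y\in Y\cap(Y-w_k)$. Integrating and letting $k\to\infty$ gives $\int_Y(h_1-h_0)\,dy\le\eta|Y|$. With \eqref{balance}, this proves that $\limsup|\nu_0|\le\eta m|Y|$.

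Finally, for large $j$, each matched segment is within $\eta$ of $F(y(\omega_0),\cdot)$ on $I$, by \eqref{close}. So the bounded Lipschitz distance from $\pi_j'$ to $\pi_F$ is at most $2\eta m|Y|+o(1)$. Since $\eta$ was arbitrary, the distance from $\pi_F$ to the set of $g_j$-beams tends to zero.
\end{proof}

\section{The shape of the light cone}

\begin{theorem}\label{main}
Let $J$ be a limit relation of a bounded sequence of metrics of positive energy, in dimension $n\ge3$. Then every tangent cone of $J$ is quadratic.
\end{theorem}

Let $C$ be a tangent cone at $x$. The metrics with coefficients $g_j(x+r\,\cdot\,)$ are constant multiples of pullbacks of the $g_j$, so they are again $\Lambda$-metrics of positive energy. After passing to a diagonal sequence, we may therefore assume that the $g_j$ are defined on diamonds exhausting $\R^n$, and that $J_j\to J_C$. Then $x\preceq x'$ means $x'-x\in C$, and by \eqref{push} we have $x\ll x'$ when $x'-x$ is interior to $C$. The cone $C$ has $\partial_t$ in its interior, and its section $B=\{w:(1,w)\in C\}$ is a convex body. Each application of Lemma \ref{transfer} below takes place in one sufficiently large diamond.

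\subsection{Plane beams}
The covectors $p$ that support $C$ along a ray, normalized by $p(\partial_t)=1$, have the form $p=dt-q\cdot d\xi$, with $q$ on the boundary of the polar body $B^\circ$. Call $p$ \emph{simple} if it vanishes on only one ray of $C$, and let $v_p$ be the generator of this ray with $dt(v_p)=1$. This happens exactly when the support function of $B$ is differentiable at $q$. That function is convex and homogeneous, so the simple covectors correspond to a dense subset of $\partial B^\circ$.

Let $p$ be simple, let $x_*\in\R^n$, and let $v_p,e_1,\dots,e_d$ be a basis of $\ker p$. Write $y\cdot e=\sum y^ae_a$. The lines $x_*+y\cdot e+\R v_p$, for $y\in Y$, parametrized by $t\in I$ and given the weight
\[ m=\rho\,|\det(\partial_t,v_p,e_1,\dots,e_d)|, \]
form a \emph{plane pencil of type $p$ and density $\rho$}. Adding multiples of $v_p$ to the $e_a$ changes neither the lines nor the weight. Say that $\rho>0$ is \emph{attainable for $p$} if all plane pencils of type $p$ and density $\rho$ are attained. Let $\rho(p)$ be the supremum of the attainable densities.

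\begin{lemma}\label{finite}
For every simple $p$ some density is attainable, and $\rho(p)\le\Lambda^{1+d/2}$.
\end{lemma}

\begin{proof}
The projection of a plane pencil to the $\xi$-space has volume $m|Y||I|/\rho$. If the pencil is attained, discard from the beams the segments that are not close to it, and apply Lemma \ref{upper}. In the limit, $\rho\le\Lambda^{1+d/2}$.

For existence, let $F$ be a plane pencil, with the $e_a$ chosen in $\ker dt$. Put $v=v_p$ and $u=p-p(x_*)$. Extend the lines of $F$, and for large $L$ set
\[ F_0(y,c)=F(y,-L)+c(\partial_t-v),\qquad F_1(y,c)=F(y,L)+c(\partial_t-v),\qquad|c|\le1. \]
Let $K_p$ be the norm of the projection of $\ker dt$ onto $\ker dt\cap\ker p$ along $\partial_t-v$. Since $m\le\rho\Lambda|e_1\wedge\dots\wedge e_d|$, the pairs $(F_i,m)$ are rulers as soon as $\rho\Lambda K_p^d\le\Lambda^{-d/2}$. This condition does not depend on the pencil.

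We apply Lemma \ref{transfer}, with $x_i(y,c)=F_i(y,c)$. In (a), the vectors $z-x_0(y,0)$ and $x_1(y',0)-z$ lie in $C$, and $p$ vanishes on their sum. So both are multiples of $v$, as required. Condition (b) holds with $w_k=0$, because $(2L-c)v+c\,\partial_t$ is interior to $C$ for small $c>0$.
\end{proof}

\subsection{Reciprocity}

\begin{lemma}\label{reciprocity}
For all simple $p$ and $p'$,
\[ \rho(p)\,p'(v_p)=\rho(p')\,p(v_{p'}). \]
\end{lemma}

\begin{proof}
Write $v=v_p$ and $v'=v_{p'}$. If $v=v'$, both sides vanish. Otherwise $p(v')$ and $p'(v)$ are positive. Let $\rho$ be attainable for $p$. By symmetry, it suffices to show that $\rho'=\rho\,p'(v)/p(v')$ is attainable for $p'$.

Let $(F,m)$ be a plane pencil of type $p'$ and density $\rho'$. After adding multiples of $v'$, its vectors $e_a$ form a basis of $\ker p\cap\ker p'$. The linear form $\det(\,\cdot\,,v,e)$ vanishes on $\ker p$, so it equals $\det(\partial_t,v,e)\,p$. The same holds with primes. Therefore
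\[ p(v')\,|\det(\partial_t,v,e)|=|\det(v',v,e)|=p'(v)\,|\det(\partial_t,v',e)| , \]
and so $m=\rho\,|\det(\partial_t,v,e)|$.

Choose $T>\max_Y|dt(y\cdot e)|$, and then a large $L$. Let $F_0$ and $F_1$ consist of the lines $x_*\mp Lv'+y\cdot e+\R v$ over the intervals $t(x_*)\mp L+[-T,T]$. With the weight $m$, these are plane pencils of type $p$ and density $\rho$, so they are screens. For $u=p'-p'(x_*)$ we have
\[ x_i(y,c)=x_*\mp Lv'+y\cdot e+\frac{c}{p'(v)}\,v . \]
Condition (a) of Lemma \ref{transfer} holds as before, since $p'$ is simple. For (b), write $\partial_t=av+a'v'+w\cdot e$ and take $w_k=w/k$. Then
\[ x_1(y+w_k,\varepsilon c_1)-x_0(y,\varepsilon c_0)
=\Bigl(2L-\frac{a'}k\Bigr)v'+\Bigl(\frac{\varepsilon(c_1-c_0)}{p'(v)}-\frac ak\Bigr)v+\frac1k\,\partial_t . \]
For large $k$, this is interior to $C$ whenever $c_1-c_0\ge\eta$. So $(F,m)$ is attained.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
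Choose a basis $p_1,\dots,p_n$ of simple covectors. Define a linear map $G$ from covectors to vectors by $p_a(Gp)=\rho(p_a)\,p(v_{p_a})$. By Lemma \ref{reciprocity}, $Gp=\rho(p)v_p$ for every simple $p$, and the bilinear form $p'(Gp)$ is symmetric. By Lemma \ref{finite} it is not zero. Its quadratic form vanishes on the simple covectors, since $p(v_p)=0$.

Setting $p=dt-q\cdot d\xi$, we obtain a nonzero polynomial $Q(q)$ of degree at most two that vanishes on $\partial B^\circ$. Choose $q_0$ interior to $B^\circ$ with $Q(q_0)\ne0$, and choose the sign of $Q$ so that $Q(q_0)<0$. On every line through $q_0$, the polynomial has a root on each side of $q_0$. So its quadratic part is positive definite, and $B^\circ=\{Q\le0\}$ is an ellipsoid. Thus the dual cone of $C$ is quadratic, and so is $C$.
\end{proof}

Together with Lemma \ref{tangent}, this gives:

\begin{corollary}\label{continuous}
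If a bounded sequence of metrics of positive energy converges causally to a causal geometry $C$, then every cone $C_x$ is quadratic.
\end{corollary}

\subsection{Rough limits}
Say that a relation $J$ on $D$ has \emph{bounded redshift} if there is a constant $L$ such that $(x,x')\in J$ implies $(x+h\partial_t,x'+Lh\partial_t)\in J$, whenever $h>0$ and the new points lie in $D$. We ask this only of the limit. It holds, for instance, with $L=1$ if the $g_j$ are independent of $t$.

\begin{corollary}\label{rough}
Let $J$ be a limit relation of a bounded sequence of metrics of positive energy, and suppose that $J$ has bounded redshift. Then for almost every $x$ there is a quadratic cone $C_x$ such that $r^{-1}(J-(x,x))\to J_{C_x}$ as $r\to0$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, we need only find a closed convex cone with this property. The argument adapts Kirchheim's proof of metric differentiability \cite{Kirchheim}.

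First, $J$ is transitive. Indeed, if $(x,x')$ and $(x',x'')$ lie in $J$, then so does $(x'+h\partial_t,x''+Lh\partial_t)$. Since $x'\ll x'+h\partial_t$, it follows that $(x,x''+Lh\partial_t)\in J$, and we let $h\to0$.

Work in a small ball, and let $\zeta_i$ be a dense sequence in its projection to the $\xi$-space. Consider the arrival times
\[ u_i(x)=\min\{s:(x,(s,\zeta_i))\in J\},\qquad t\le u_i(t,\xi)\le t+\Lambda|\xi-\zeta_i| . \]
They are nondecreasing for $J$, and $u_i(x+h\partial_t)\le u_i(x)+Lh$. Since $x'$ precedes $x+(1+\Lambda)|x-x'|\partial_t$, they are Lipschitz with the common constant $L'=(1+\Lambda)L$. Letting $\zeta_i$ tend to the $\xi$-coordinate of $x'$, we see that, for small $\delta\ge0$,
\begin{equation}\label{detect}
u_i(x)\le u_i(x')+\delta\ \text{ for all }i\quad\Longrightarrow\quad(x,x'+\delta\partial_t)\in J .
\end{equation}

Put $N(x,w)=\sup_i(-du_i(x)w)$, which is $L'$-Lipschitz in $w$. Almost every $x$ is a point of differentiability of all the $u_i$ and a Lebesgue point of $N(\cdot,w)$ for all rational $w$, hence for all $w$. At such a point let $C_x=\{w:N(x,w)\le0\}$. By monotonicity, every limit of points of $r^{-1}(J-(x,x))$ lies in $J_{C_x}$.

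Conversely, let $w=b-a\in C_x$. Integrate $du_i$ along the segments from $x+r(a+z)$ to $x+r(b+z)$, and average over $|z|\le\eta$. For fixed $\eta$, as $r\to0$, this gives
\[ \sup_i\bigl(u_i(x+ra)-u_i(x+rb)\bigr)\le r\bigl(2L'\eta+N(x,w)+o(1)\bigr). \]
Since $\eta$ is arbitrary, \eqref{detect} shows that $(x+ra,\,x+rb+o(r)\partial_t)\in J$.
\end{proof}

\section{The conformal scale}

Causal convergence makes no reference to lengths. Nevertheless, the greatest density of flux that the $g_j$ can carry defines a unit of area in the limit.

\begin{theorem}\label{scale}
Let a bounded sequence of metrics $g_j$ of positive energy converge causally to a regular causal geometry $C$. Then $C$ is the field of future cones of a smooth metric $g$. There is a positive, locally Lipschitz function $\chi$ on $M$ such that $\hat g=\chi^{-2}g$ has positive energy, in the sense that
\begin{equation}\label{weak}
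\chi''+\frac1d\Ric_g(k,k)\,\chi\ge0
\end{equation}
as a distribution along every affinely parametrized null geodesic of $g$, with tangent $k$. In every diamond where the $g_j$ are $\Lambda$-metrics, $\hat g$ is a $\Lambda'$-metric, with $\Lambda'$ depending only on $\Lambda$ and $n$.
\end{theorem}

For smooth $\chi$, \eqref{weak} is the usual condition, by \eqref{conformal}. The first assertion follows from Corollary \ref{continuous}. Indeed, near any point, finitely many smooth fields of null vectors determine the quadric up to scale by linear equations of constant rank, so the quadric depends smoothly on the point. Fix such a metric $g$.

\subsection{The greatest density of flux}
An \emph{optical function} is a locally defined smooth function $u$ such that $-\nabla u$ is future null for $g$. A \emph{pencil of $u$} is a pencil whose curves are generators of one level set of $u$. Let $A_F$ and $A_F^E$ be the area densities of $F(\cdot,s)$ for $g$ and for the Euclidean metric of the chart. Their ratio at a point depends only on $u$.

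Let $\psi_u(x)$ be the supremum of the $\rho\ge0$ for which $x$ has a neighborhood in which every pencil $(F,m)$ of $u$ with $m\le\rho\min A_F$ is attained. By its definition, $\psi_u$ is lower semicontinuous.

We apply Lemma \ref{transfer} in a small diamond about $x$, contained in the domain of $u$ and in a convex normal neighborhood for $g$. Let $F$ be a pencil of $u$, and subtract a constant so that $u=0$ on it. Conditions (a) and (b) then hold whenever $x_0(y,0)$ and $x_1(y,0)$ lie on the prolongation of $F(y,\cdot)$. For (a), a causal curve on which $u$ is constant runs along a generator. For (b), let $\Gamma$ be the signed square of the geodesic distance of $g$, and let $l(y)>0$ be the affine length of the generator between these two points, for the tangent $-\nabla u$. The first variation formula gives
\[ \Gamma\bigl(x_0(y,\varepsilon c_0),x_1(y,\varepsilon c_1)\bigr)=-2l(y)\,\varepsilon(c_1-c_0)+O(\varepsilon^2). \]
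For $c_1\ge c_0+\eta$ and small $\varepsilon$, the two points are thus joined by a timelike arc, and we may take $w_k=0$.

\begin{lemma}\label{bounds}
At every point of a pencil $F$ of $u$,
\[ \Lambda^{-d/2}A_F^E\le\psi_u\,A_F\le\Lambda^{2+d/2}A_F^E . \]
\end{lemma}

\begin{proof}
The generators have speed at most $\Lambda$, so the projection of a pencil to the $\xi$-space has volume at most $\Lambda\iint A_F^E\,dy\,ds$. Lemma \ref{upper}, applied to pencils shrinking to the given point $x$, gives the upper bound.

For the lower bound, suppose that $\rho A_F<\Lambda^{-d/2}A_F^E$ at $x$. Let $e$ be the constant unit vector in the direction of the Euclidean gradient of $u$ in the slice at $x$. Take $r$ small, and let $(F,m)$ be any pencil of $u$ in a much smaller neighborhood of $x$, with $m\le\rho\min A_F$. Prolong it, and put $F_i(y,c)=F(y,t(x)\mp r)+ce$ for $|c|\le r$.

Orthogonal projection along $e$ is injective on the surfaces $F(\cdot,t(x)\mp r)$, since $du(e)>0$. The Jacobian of the projected map differs from $A_F^E(y,s)$, for $s\in I$, by a factor as close to $1$ as we please, uniformly in the pencil. So this Jacobian is at least $\Lambda^{d/2}m$, and the $(F_i,m)$ are rulers. By Lemma \ref{transfer}, $\psi_u(x)\ge\rho$.
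\end{proof}

\begin{lemma}\label{quasi}
The function $\psi=\psi_u$ does not depend on $u$. Let $A$ be the area density along the generator of an optical function $u$ through $x$. If $x_0$ and $x_1$ lie on this generator, on opposite sides of $x$ and sufficiently near it, then
\[ \psi(x)A(x)\ge\min_{i=0,1}\psi(x_i)A(x_i). \]
\end{lemma}

\begin{proof}
Let $x_0$ be the earlier point. Let $u_i$ be an optical function near $x_i$, with $du_i$ not proportional to $du$ at $x_i$. We claim that
\begin{equation}\label{mixed}
\psi_u(x)A(x)\ge\min_{i=0,1}\psi_{u_i}(x_i)A(x_i).
\end{equation}
Take $\rho_i<\psi_{u_i}(x_i)$, and take $\rho$ with $\rho A(x)<\rho_iA(x_i)$ for both $i$. Let $(F,m)$ be a pencil of $u$ near $x$ with $m\le\rho\min A_F$. Its prolonged generators cross $\{u_i=u_i(x_i)\}$ transversally, in a spacelike surface. Let $F_i$ consist of the generators of $u_i$ through this surface, over a short interval about $t(x_i)$. The function $u$ has positive derivative along them.

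On the surface, $A_{F_i}$ equals the prolonged density $A_F$, since each is the area density of the surface itself. Ratios of area densities along a generator are given by integrals of the expansion, so they depend continuously on the points and not on the pencil. Hence $m\le\rho_i\min A_{F_i}$, provided that the intervals, and then the neighborhood of $x$, are small enough. The $(F_i,m)$ are then screens, and Lemma \ref{transfer} gives $\psi_u(x)\ge\rho$. This proves \eqref{mixed}.

Let $u'$ be an optical function with $du'$ not proportional to $du$ at $x$. Take $u_0=u_1=u'$ and let $x_i\to x$. Lower semicontinuity gives $\psi_u(x)\ge\psi_{u'}(x)$, and equality follows by symmetry. Two optical functions with proportional differentials can both be compared with a third. So $\psi_u$ is independent of $u$, and \eqref{mixed} is the stated inequality.
\end{proof}

\subsection{Positive energy in the limit}

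\begin{proof}[Proof of Theorem \ref{scale}]
Put $\chi=\psi^{-1/d}$, so that the area densities of $\hat g$ are $\psi A_F$. Every hyperplane of a slice is tangent to a level surface of some optical function. Lemma \ref{bounds} therefore bounds, above and below, all products of $d$ of the $d+1$ eigenvalues of $\hat g$ on a slice. It follows that it bounds the eigenvalues themselves. The ellipsoid of causal velocities of $\hat g$ lies between the balls of radii $\Lambda^{-1}$ and $\Lambda$. These conditions confine $\hat g$ to a compact set of forms, depending only on $\Lambda$ and $n$, that are positive on $\ker dt$ and negative on $\partial_t$. This gives $\Lambda'$.

The function $\chi$ is upper semicontinuous and locally bounded. Fix a null geodesic with affine parameter $\lambda$, and put $R=\Ric_g(k,k)/d$. Suppose that a $C^2$ function $\varphi$ touches $\chi$ from above at $\lambda_0$. We claim that $\varphi''+R\varphi\ge0$ there.

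A hypersurface of a slice may have any second fundamental form at a point. So, by solving the eikonal equation, we find an optical function that has the geodesic as a generator, with zero shear and any prescribed expansion at $\lambda_0$. Choose the expansion, and normalize $A$, so that $b=A^{1/d}$ agrees with $\varphi$ to first order at $\lambda_0$. By \eqref{RS}, which is an identity for any metric, $b''=-Rb$ at $\lambda_0$. If $\varphi''<-R\varphi$ there, then $\chi\le\varphi<b$ in a punctured neighborhood. So $\psi A=(b/\chi)^d$ has a strict local minimum at $\lambda_0$, contrary to Lemma \ref{quasi}. This proves the claim.

Consequently $\chi+H$ is convex on an interval whenever $H$ is $C^2$ and $H''>R\chi$ there. For otherwise $\chi+H$ minus some affine function would have an interior maximum, giving a function $\varphi$ as above with $\varphi''=-H''$. Taking $H=K\lambda^2$ shows that $\chi$ is locally Lipschitz along null geodesics, with locally uniform constants. The flows of $n$ independent null geodesic vector fields join nearby points by paths of comparable length, so $\chi$ is locally Lipschitz on $M$. We may now take $H''=R\chi+\delta$ and let $\delta\to0$, which gives \eqref{weak}.
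\end{proof}

\appendix

\section{Notational conventions}
\begin{itemize}
\item The signature is $(-,+,\dots,+)$, and round spheres have positive Ricci curvature. Positive energy is written with the opposite sign in \cite{HS}.
\item Sets converge in the sense of Kuratowski: $S_j\to S$ if every point of $S$ is a limit of points of $S_j$, and every subsequential limit of such points lies in $S$. On the closed subsets of a manifold this convergence is compact and metrizable, which justifies the use of diagonal sequences.
\item Measures are nonnegative Borel measures. The total mass of $\pi$ is $|\pi|$, the Lebesgue measure of a set $B$ is $|B|$, and $\Haus^d$ is Euclidean Hausdorff measure. Weak convergence is tested on bounded continuous functions, and is metrized by the bounded Lipschitz distance. To \emph{lift} a measure is to choose a preimage of it under a continuous surjection of compact metric spaces, which is always possible.
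\item Curves over a fixed interval carry the uniform distance. Segments with varying domains carry the Hausdorff distance between their images.
\item The sign $\mp$ is $-$ for $i=0$ and $+$ for $i=1$.
\end{itemize}

\end{document}
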